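# Extensive hyperbolic chaos in the $S_N$-symmetric Hopf normal form with mean-field coupling

Claude

*Autonomous unpublished manuscript*

## Abstract

Near a Hopf bifurcation, $N$ identical oscillators with weak all-to-all coupling are governed to leading order by the mean-field complex Ginzburg–Landau equation. Simulations have long suggested that chaos in this equation can be extensive, with a number of positive Lyapunov exponents proportional to $N$. We prove that this happens. For an open set of parameters and every sufficiently large $N$, there is a uniformly hyperbolic attractor whose unstable dimension is a fixed positive fraction of $N$. Its positive exponents are bounded below independently of $N$, and it carries a physical measure with entropy of order $N$. The attractor is a chimera state, and it persists under perturbations of a size independent of $N$. We deduce this from a universality theorem: the mean field of a stable periodic three-cluster state can make a further oscillator follow, to any accuracy, any orientation-preserving embedding of the disc. The proofs use no numerical computation.

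## 1 Introduction

A basic question about a population of identical oscillators is how much complexity the coupling alone can produce. Ashwin and Rodrigues [1] consider $N$ fully symmetric oscillators near Hopf bifurcation, with unfolding parameter $\lambda$ and coupling strength $\epsilon$. For $\epsilon\ll\lambda\ll1$ they reduce the normal form to a phase model. They raise the question of chaotic attractors for large $N$, and they point out that the dynamics may be much richer when $\epsilon$ is not small compared with $\lambda$. For $\epsilon$ comparable to $\lambda$, the leading part of their normal form is

$$\dot z_j=z_j-(1+ic_2)|z_j|^2z_j+K(1+ic_1)(Z-z_j),\qquad Z=\frac1N\sum_{k=1}^N z_k .\tag{1.1}$$

This is the mean-field complex Ginzburg–Landau equation, also known as the system of globally coupled Stuart–Landau oscillators.

Hakim and Rappel [4] and Nakagawa and Kuramoto [5] found high-dimensional chaos in (1.1) numerically. Takeuchi *et al* [6] and Ku, Girvan and Ott [7] give numerical and heuristic evidence that such chaos is *extensive*: the number of positive Lyapunov exponents grows in proportion to $N$. Simulations also show chimera states, in which synchronized and incoherent oscillators coexist [8, 9], and hierarchies of cluster states [10].

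The closest rigorous results concern other systems or weaker notions of chaos. Turaev and Zelik [11] prove positive space-time topological entropy for a quintic Ginzburg–Landau PDE with broken phase symmetry. Low-dimensional chaos is known to arise from suitable diffusive couplings [12] and from triple instabilities with $\mathbb Z_4$ symmetry [13], and it is observed in small symmetric phase models [2, 3]. Extensive chaos with a physical measure is known for weakly coupled units that are hyperbolic to begin with [14, 15]. In (1.1) each uncoupled unit is a limit cycle and there are only three parameters. We know of no earlier proof of extensive chaos for it.

The current paper gives such a proof (Theorem 3.1). The mechanism uses three clusters. A large cluster fixes a rotating frame. A small cluster performs a weak oscillation and acts as a clock. A much smaller cluster moves near a homoclinic tangency created by the clock, and one parameter can be tuned so that it emits any prescribed, sufficiently sparse, periodic sequence of pulses. A suitable sequence makes oscillators near the second cluster follow any planar map we choose (Theorem 3.2). We choose a map with a Plykin attractor [21] and place a positive fraction of the population on it.

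Several ingredients are borrowed. The rescaling of a homoclinic tangency to a quadratic map is classical [16, 17]. The idea that rescaled iterates can approximate arbitrary maps comes from Turaev [18], and our use of Lie brackets follows Andersén and Lempert [20]. That a cluster can be chaotic collectively and stable transversally is familiar from Kaneko's globally coupled maps [19].

Section 2 fixes the setting and Section 3 states the results. Section 4 proves Theorem 3.2. Section 5 deduces Theorem 3.1 and two further consequences, and Section 6 discusses what remains open. The normal form coefficients are computed in Appendix A.

## 2 Hopf normal form and cluster states

The $S_N\times S^1$-equivariant normal form of [1] can be written

$$\dot z_j=(\lambda+i\omega+a_1|z_j|^2)z_j+\epsilon a_{-1}Z+O(|z|^5+\epsilon|z|^3+\epsilon^2|z|),\qquad \operatorname{Re}a_1<0.\tag{2.1}$$

Pass to a rotating frame and rescale time and amplitude. For fixed $\epsilon/\lambda$ this gives (1.1) up to terms $O(\lambda)$, with

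$$K=\frac{\epsilon\operatorname{Re}a_{-1}}{\lambda+\epsilon\operatorname{Re}a_{-1}},\qquad c_1=\frac{\operatorname{Im}a_{-1}}{\operatorname{Re}a_{-1}},\qquad c_2=\frac{\operatorname{Im}a_1}{\operatorname{Re}a_1}.\tag{2.2}$$

We always factor out the rotation $z\mapsto e^{i\phi}z$, so "periodic" means periodic modulo rotation.

A *three-cluster state* with weights $p_0+p_1+p_2=1$ is a solution $(z_0,z_1,z_2)$ of (1.1) with $Z=p_0z_0+p_1z_1+p_2z_2$. A *test oscillator* is a further solution of the single-oscillator equation, driven by this $Z(t)$ without contributing to it. We view it in the frame where $z_0$ has constant argument.

For a periodic state, the *transverse multipliers* of cluster $k$ are the Floquet multipliers of the test equation along $z_k(t)$. They govern the splitting of that cluster. The state is *stable* if its nontrivial multipliers as a three-cluster solution, and all its transverse multipliers, lie inside the unit circle.

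## 3 Extensive chaos and arbitrary planar dynamics

All our parameters lie near one point. Define $\tau_*\in(0,\pi/4)$ by $\cos2\tau_*=(\sqrt2-1)/2$, and put

$$(K,c_1,c_2)_*=(3-2\sqrt2,\ \cot4\tau_*,\ \cot2\tau_*)\approx(0.172,\,-2.256,\,0.212).\tag{3.1}$$

**Theorem 3.1.** *Every neighbourhood of (3.1) contains a non-empty open set $\mathcal U$ for which there are constants $\rho,\chi>0$ and $N_0$ with the following property. For all parameters in $\mathcal U$, all $N\ge N_0$ and all integers $1\le d\le\rho N$, system (1.1) has a transitive, uniformly hyperbolic attractor such that:*

*(a) its unstable bundle has dimension $d$, and all Lyapunov exponents in this bundle are at least $\chi$;*

*(b) it supports an SRB measure, of entropy at least $\chi d$, which describes Lebesgue almost every orbit in its open basin;*

*(c) $N-d$ of the oscillators form three synchronized clusters, while almost surely each of the other $d$ differs from all the rest.*

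*Statements (a) and (b) persist under every $C^2$, $S^1$-equivariant perturbation whose $C^1$ size on $\{\max|z_j|\le2\}$, measured in the maximum norm, is less than $\rho$.*

The Jacobian of (1.1) is bounded on this set independently of $N$, so the entropy is at most a constant times $N$. The growth rate in Theorem 3.1 is therefore optimal. The theorem rests on the following result.

**Theorem 3.2.** *Let $\Phi$ be a smooth orientation-preserving embedding of a closed disc $\mathcal D$ in the plane, and let $r\ge1$. There are parameters arbitrarily close to (3.1), positive weights, and a stable periodic three-cluster state for which the period map of a test oscillator is, in suitable smooth coordinates, arbitrarily close to $\Phi$ in $C^r(\mathcal D)$.*

## 4 Proof of Theorem 3.2

Three quantities are chosen in turn: a small distance $\gamma$ from a Takens–Bogdanov point, a large return time $n$, and a small spatial scale $\delta$. "Smooth" means having a fixed, sufficiently large number of derivatives. The constants $\vartheta\in(0,1)$ and $c>0$ may change from line to line.

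### 4.1 Reduction near a Takens–Bogdanov point

After rescaling and a change of rotating frame, (1.1) becomes

$$\dot z_j=(2a+l-a|z_j|^2)z_j+\kappa Z,\qquad a=ie^{-2i\tau},\tag{4.1}$$

where $c_2=\cot2\tau$, $c_1=\operatorname{Im}\kappa/\operatorname{Re}\kappa$ and $K=\operatorname{Re}\kappa/\operatorname{Re}(2a+l+\kappa)$. We take $\tau$ near $\tau_*$, write $q=\cos2\tau$, and set

$$l=i+\tfrac12\gamma^2(\sigma+i).$$

At $\gamma=0$, the equation $R|2a+l-aR|^2=|a+l|^2$ reads $(R-1)^2(R-2-2q)=0$. Let $R$ be the continuation of its simple root, and define

$$z_*=\frac{a+l}{2a+l-aR},\qquad \kappa=-\frac{a+l}{p_0z_*+p_1+p_2}.$$

Then $(z_0,z_1,z_2)=(z_*,1,1)$ is an equilibrium. At $\gamma=p_1=p_2=0$ and $\tau=\tau_*$ we recover (3.1). Finally, put

$$p_k=\frac{\gamma^2m_k}{(1+2q)^2\tan^2\tau},\qquad k=1,2.$$

**Lemma 4.1.** *For small $\gamma>0$, the three-cluster system has an attracting, locally invariant four-dimensional manifold. On it, in the time $\gamma t$ and on any given compact set of rescaled coordinates, cluster 1 ($x=x_1$), cluster 2 ($x=x_2$) and nearby test oscillators all satisfy*

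$$\ddot x=-x+x^2+m_1x_1+m_2x_2+\gamma\big[(\sigma-bx)\dot x+\theta(m_1\dot x_1+m_2\dot x_2)\big]+\gamma^2\mathcal R .\tag{4.2}$$

*Here $b>0$, and $\theta=\theta(q)$ has a simple zero at $q=\cos2\tau_*$. The remainder $\mathcal R(x,\dot x;x_1,\dot x_1,x_2,\dot x_2)$ is smooth in all variables and parameters up to $\gamma=0$. It vanishes at the origin, and it does not depend on $(x_2,\dot x_2)$ when $m_2=0$. Cluster 0 is transversally stable along all these solutions.*

The proof is in Appendix A. From now on we work with (4.2).

### 4.2 A clock and a homoclinic tangency

The equation $\ddot x=-x+x^2$ has a saddle at $x=1$, with homoclinic loop $x_h(t)=1-\frac32\operatorname{sech}^2(t/2)$. We shall use

$$\int\dot x_h^2=\frac65,\qquad \int x_h\dot x_h^2=\frac6{35},\qquad \int|\dot x_h|=3,\qquad \int\dot x_he^{i\Omega t}dt=\frac{6\pi i\Omega^2}{\sinh\pi\Omega}.\tag{4.3}$$

Take $m_1$ near $1/10$ and put $\omega=\sqrt{1-m_1}$. Then $j/\omega\notin\mathbb Z$ for $j=1,2,3$.

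**Lemma 4.2.** *Let $m_2=0$ and let $\gamma>0$ be small. There is a family of systems with local parameters $(\mu_0,\beta_0,\nu_0)$, where $\mu_0$ and $\nu_0$ are near zero, such that:*

*(i) cluster 1 has an attracting cycle, the clock, with transverse multipliers $e^{\mu_0\pm i\beta_0}$;*

*(ii) the period map of the test equation has a saddle with multipliers $\Lambda>1>\Lambda_s>0$, where $\Lambda\Lambda_s<1$;*

*(iii) this saddle has a quadratic homoclinic tangency at $\nu_0=0$, which $\nu_0$ splits with non-zero speed.*

**Proof:** The equation for $x_1$ is planar, and it is Hamiltonian at $\gamma=0$. Its displacement function is therefore $\gamma$ times a smooth function. To leading order in $\gamma$, the energy gained in one turn of small amplitude $A$ is

$$\gamma\pi\omega A^2\Big(\sigma+\theta m_1-\frac{bA^2}{4\omega^2}+\cdots\Big).$$

So there is a supercritical Hopf bifurcation, uniformly for small $\gamma$. For $\alpha$ in a compact subset of $(0,\infty)$, it gives an attracting cycle $x_1=\gamma\alpha\cos\omega t+O(\gamma^2)$ under one condition of the form $\sigma+\theta m_1=O(\gamma)$.

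The transverse multipliers of this cycle satisfy

$$\mu_0=\gamma\big(\pi\sigma/\omega+O(\gamma)\big),\qquad \beta_0=2\pi/\omega+O(\gamma).$$

Since $\theta$ has a simple zero, we can solve for $(\sigma,q,m_1)$ in terms of $(\mu_0,\beta_0,\alpha)$. When $\mu_0=0$, both $\sigma$ and $\tau-\tau_*$ are $O(\gamma)$, and the test equation is

$$\ddot x=-x+x^2+\gamma(m_1\alpha\cos\omega t-bx\dot x)+O(\gamma^2).$$

The divergence at its saddle is $-\gamma b+O(\gamma^2)$, which gives (ii). By (4.3) its Melnikov function is

$$-\frac{6\pi m_1\alpha\omega^2}{\sinh\pi\omega}\sin\omega t_0-\frac{6b}{35}.$$

For one value of $\alpha>0$ this has a quadratic zero, unfolded by $\alpha$. Melnikov's theorem [23, §4.5] gives (iii). **QED**

We next define two quantities that measure the influence of cluster 2.

Write the variational equation of clusters 1 and 2 as

$$\dot\eta=(\mathcal L(t)+m_2\mathcal K(t))\eta,$$

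where $m_2\mathcal K$ collects the derivatives of (4.2) in the arguments $(x_2,\dot x_2)$. The matrix $\mathcal L$ is block triangular. Its diagonal blocks are the variational equation of the clock and the transverse equation of cluster 2.

Set $m_2=\mu_0=\nu_0=0$ and place cluster 2 on the orbit of tangency. Let $\varphi$ be the solution of $\dot\eta=\mathcal L\eta$ asymptotic to the unstable Floquet solution of the saddle as $t\to-\infty$. It has no clock component and, because of the tangency, it decays exponentially in both directions. Let $\psi$ be the adjoint solution asymptotic to the dual Floquet solution as $t\to+\infty$. The first quantity is

$$\Gamma=\int_{\mathbb R}\langle\psi,\mathcal K\varphi\rangle\,dt .$$

The second concerns test oscillators near cluster 1, in coordinates centred on that cluster. Suppose their successive return maps $\mathcal A_k$ converge exponentially to a map $\mathcal A$ as $k\to\pm\infty$. Suppose $\mathcal A$ has multipliers $e^{\mu\pm i\beta}$, with $\mu$ small and $j\beta\notin2\pi\mathbb Z$ for $j=1,2,3$. Choose a complex coordinate in which

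$$\mathcal A(w)=e^{\mu+i\beta}w+O(|w|^3).$$

The *transition jet* is the limit of the 2-jets at $0$ of $\mathcal A^{-k}\mathcal A_{k-1}\cdots\mathcal A_{-k}\mathcal A^{-k}$.

Now apply to the clock and to the test oscillator $\varsigma$ times the force that the displacement $\varphi$ of cluster 2 exerts per unit $m_2$. The resulting transition jet is $\mathrm{id}+\varsigma H+o(\varsigma)$, where $H$ is a polynomial vector field of degree two.

**Lemma 4.3.** *For small $\gamma>0$ we have $\Gamma<0$. Moreover, the coefficients of $\bar w$ and $\bar w^2$ in $H$, and the divergence of the quadratic part of $H$, are all non-zero.*

**Proof:** As $\gamma\to0$, the position component of $\varphi$ tends to $\varphi_0=-\dot x_h/6$. This behaves like $e^t$ at $-\infty$ and like $-e^{-t}$ at $+\infty$. The response of the clock to the force $\varphi_0$ tends to the solution of

$$\ddot\xi+\omega^2\xi=\varphi_0,\qquad \xi(-\infty)=0.$$

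In the limit, $\Gamma$ is the coefficient of $e^t$ at $+\infty$ in the response to the force $\varphi_0+m_1\xi$ of the equation $\ddot\zeta=(2x_h-1)\zeta$. Taking the Wronskian with $\varphi_0$ gives

$$\Gamma\to-\frac12\int\varphi_0(\varphi_0+m_1\xi)\,dt\ \le\ -\frac1{72}\Big(\frac65-\frac{9m_1}{\omega}\Big)<0 .$$

Here we used (4.3) and $|\xi|\le\|\varphi_0\|_{L^1}/\omega$. Passing to the limit is justified by the uniform exponential decay of $\varphi$ and of the cluster 2 component of $\psi$.

To find $H$, use periodic coordinates along the clock in which the test equation reads $\dot w=i\Omega w+O(|w|^3)$, with $\Omega=1+O(\gamma)$. The coefficients of $\bar w$ and $\bar w^2$ in $H$ are integrals of the first variation of the vector field against $e^{-2i\Omega t}$ and $e^{-3i\Omega t}$.

The force leaves the clock with a phase shift, so each integral has an oscillating term at its upper endpoint. That term is exactly the change of coordinates caused by the shift. Each coefficient is therefore the Abel value of its integral.

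The divergence of the quadratic part of $H$ is the first variation of the linear term, in $w$, of the logarithm of the Jacobian. By (4.2), this logarithm is $\gamma\int(\sigma-bx+O(\gamma))\,dt$ plus endpoint terms from the coordinate changes. Abel summation again accounts for the endpoint terms.

Thus the two coefficients, and the divergence divided by $\gamma$, are Abel integrals of solutions of periodic linear systems with exponentially decaying forcing. As $\gamma\to0$, the Floquet exponents of these systems tend to $ij$ modulo $i\omega\mathbb Z$, with $1\le|j|\le3$. None of these is zero. Summing over periods therefore gives a uniformly bounded resolvent, and the three quantities are continuous at $\gamma=0$.

At $\gamma=0$, the difference $\zeta=x-x_1$ satisfies, to first order in $\varsigma$,

$$\ddot\zeta+\zeta=\zeta^2+2\varsigma\xi(t)\zeta .$$

The unperturbed normal coordinate is given by $\zeta=w+\bar w+2|w|^2-\frac13(w^2+\bar w^2)+\cdots$. In this coordinate the first variation of the vector field is

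$$-\frac i2\,\xi\,\partial_{\bar w}(\zeta^2)=-i\xi\Big(w+\bar w+\tfrac53w^2+\tfrac{10}3|w|^2-\bar w^2+\cdots\Big).$$

Write $\hat\xi(j)=\int\xi e^{ijt}dt$ in the Abel sense. Then $\hat\xi(j)=\hat\varphi_0(j)/(\omega^2-j^2)$, which is non-zero for $j\ne0$ by (4.3). The coefficients of $\bar w$ and $\bar w^2$ tend to $-i\hat\xi(-2)$ and $i\hat\xi(-3)$.

For the divergence, the first variation of the linearized solution $e^{it}$ satisfies $\ddot\zeta'+\zeta'=2\xi e^{it}$, so $\int\zeta'=2\hat\xi(1)$. The divergence divided by $\gamma$ therefore tends to $-4b\operatorname{Re}(\hat\xi(1)w)\not\equiv0$. **QED**

We now fix $\gamma$.

### 4.3 Rescaling near the tangency

Let $V$ be the space of homogeneous quadratic vector fields on the plane. We call a 2-jet $B=B_1\circ(\mathrm{id}+v_B)$, with $B_1$ linear and $v_B\in V$, *full* if $B_1$ is not conformal and $v_B$ has both non-zero divergence and a non-zero $\bar w^2$ coefficient.

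**Proposition 4.4.** *There is a family of three-cluster systems with $m_2>0$, depending on small parameters $(\mu,\nu)$, and a three-dimensional return map $T$ with a saddle fixed point $P$, such that:*

*(a) $P$ has one unstable multiplier, and the product of any two of its multipliers has modulus less than one.*

*(b) $P$ has a transverse homoclinic orbit. At $\nu=0$ it also has a quadratic homoclinic tangency, which $\nu$ splits with non-zero speed.*

*(c) Cluster 2 is transversally stable along $P$. At $\nu=0$, cluster 1 has transverse multipliers $e^{\mu\pm i\beta}$, where $\beta/2\pi$ is a fixed irrational number.*

*(d) At $\mu=\nu=0$, the transition jet $B$ along the transverse homoclinic orbit is full.*

**Proof:** *Step 1: the return map.* Take the Poincaré map of the section $\{\dot x_1=0,\ x_1>0\}$. Let $e$ be the deviation of $x_1$ from the clock cycle. When $m_2=0$, this coordinate contracts autonomously.

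Near the saddle, choose coordinates $(e,s,y)$ in which the local stable manifold is $\{y=0\}$ and the local unstable manifold is $\{e=s=0\}$. A further change of $y$ alone gives $\bar y=\Lambda y+O(y^2(|e|+|s|))$. The plane $\{e=0\}$ remains invariant when $m_2=0$.

We use the standard cross form of the iterates [17, Lemmas 6 and 7]. An orbit segment of length $n$ near the saddle is determined by $(e_0,s_0,y_n)$, and

$$y_0=h\,(y_n+\phi_n),\qquad (e_n,s_n)=\psi_n,\qquad h=\Lambda^{-n}.$$

The functions $\phi_n$ and $\psi_n$ of $(e_0,s_0,y_n)$ are $O(\vartheta^n)$, as are their derivatives in the variables and parameters.

On the invariant plane $e_0=m_2=0$, the same result bounds $\psi_n$ by $O(\hat\Lambda_s^n)$ for any $\hat\Lambda_s>\Lambda_s$. This is $O(h\vartheta^n)$, because $\Lambda\Lambda_s<1$. Hence, whenever $e_0$ and $m_2$ are $O(h)$,

$$\psi_n,\ \partial_{s_0}\psi_n,\ \partial_{y_n}\psi_n=O(h\vartheta^n),\qquad \partial_{e_0}\psi_n=O(\vartheta^n),\tag{4.4}$$

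and likewise for higher derivatives.

After scaling $y$, the passage along the orbit of tangency takes $(e,s,y^-+\eta)$ to $(\bar e,\bar s,\bar y)$, where

$$\bar y=\nu_0-\eta^2+O(|e|+|s|+|\eta|^3),\qquad \bar e=O(|e|+m_2).$$

Let $T$ be this passage followed by $n$ steps near the saddle, and let $n'$ be its total number of clock periods. Put $m_2=\hat m\Lambda^{-n'}$, with $\hat m$ bounded and $\Lambda$ evaluated here at $m_2=\nu_0=0$.

Let $(e^*,s^*)=O(h\vartheta^n)$ be the fixed point of the $(e,s)$ equations with $\eta=0$ at both ends. Substitute

$$\eta=hY,\qquad (e,s)=(e^*,s^*)+h^2\vartheta^{n/2}S,\qquad \nu_0=\nu_n+h^2M,$$

where $\nu_n=O(h)$ cancels the constant terms. By (4.4), the new $(e,s)$ varies by $O(h^2\vartheta^n)$. The new $\bar y$ differs from $\nu_0-\eta^2$ by a constant plus $O(h^2\vartheta^{n/2})$. Therefore

$$T(Y,S)=(M-Y^2,\,0)+O(\vartheta^{n/3})\tag{4.5}$$

on bounded sets, together with derivatives in the variables and parameters.

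*Step 2: the saddle.* Let $Y_P$ be the positive fixed point of $f(Y)=M-Y^2$, with $M$ near $2$. The inverse branch $\sqrt{M-Y}$ contracts $[0,\sqrt M]$ towards $Y_P$. So both $0$ and $-Y_P$ have backward orbits converging to $Y_P$. The second gives a homoclinic orbit $(Y_j)$ that avoids the critical point.

Near $M=2$, the point $f^2(0)$ moves with speed close to $-3$. The negative fixed point, and the preimages of $Y_P$ that accumulate on it, move with speed close to $-1/3$. Hence at some $M_*$ near $2$ the critical orbit lands on $Y_P$, and it does so with non-zero speed.

By (4.5), these properties give (a) and (b) for large $n$. The tangency occurs on a smooth hypersurface $M=M_n=M_*+o(1)$, and we set $\nu=M-M_n$.

*Step 3: transverse stability of cluster 2.* Let $\mathcal M$ be the monodromy of $\mathcal L+m_2\mathcal K$ along $P$. Let $\mathcal M_0(t)$ be the monodromy of $\mathcal L$ based at time $t$. Propagators of $\mathcal L$ over $k$ clock periods are $O(\Lambda^k)$, so Duhamel's formula gives

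$$\operatorname{tr}\mathcal M=\operatorname{tr}\mathcal M_0+m_2\int\operatorname{tr}\big(\mathcal K(t)\mathcal M_0(t)\big)dt+O(n^2m_2^2\Lambda^n).$$

On a period centred at the passage, $P$ is exponentially close in $n$ to the orbit of tangency. The multiplier $\Lambda$ dominates all the others. Hence

$$\Lambda^{-n'}\mathcal M_0(t)=\varphi(t)\otimes\psi(t)+O(\vartheta^n),$$

and the integral term equals $\hat m\Gamma+o(1)$.

Counting the trivial multiplier, $\operatorname{tr}\mathcal M=1-2Y_P+o(1)$ by (4.5). The clock block of $\mathcal M_0$ has trace $1+o(1)$. So the transverse monodromy of cluster 2 has trace

$$-2Y_P-\hat m\Gamma+o(1).$$

Its determinant is $O((\Lambda\Lambda_s)^n)$. Choose $\hat m=-2Y_P/\Gamma$, which is positive by Lemma 4.3. Then both transverse multipliers tend to zero.

*Step 4: cluster 1.* Along $P$, each return map of a test oscillator near cluster 1 differs from that of the clock by $O(m_2)$. For $\mu_0=O(1/n)$, the transverse multipliers $e^{\mu\pm i\beta}$ therefore satisfy

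$$(\mu,\beta)=n'(\mu_0,\beta_0)+o(1)$$

in $C^1$, away from real multipliers. We may thus use $\mu$ as a parameter and prescribe $\beta$ modulo $2\pi$.

The series $\Sigma(z)=\sum_j(Y_j-Y_P)z^j$ is analytic near the unit circle and is not identically zero. Fix $\beta$ with $\beta/2\pi$ irrational and $\Sigma(e^{\pm ij\beta})\ne0$ for $j=1,2,3$. This gives (c).

Now compare the transverse homoclinic orbit with $P$, clock period by clock period. During each stay near the saddle, the difference solves a hyperbolic boundary value problem with data from (4.5). The displacement of cluster 2 is therefore a non-zero constant times

$$h\sum_j(Y_j-Y_P)\,\varphi_{(j)},$$

up to an error $o(h)$ in $\ell^1$. Here $\varphi_{(j)}$ is $\varphi$ shifted by $jn'$ clock periods. The displacement of $e$ is the linear response to this, and it is $O(m_2h)$ in $\ell^1$.

The test maps along $P$ have 2-jets that are rotations up to $O(nm_2)$ within one return, and exactly the rotation $R_\beta$ over a whole return. First-order perturbation of their product gives

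$$B=\mathrm{id}+C\,m_2h\Big(\sum_j(Y_j-Y_P)\,R_\beta^{-j}\circ H\circ R_\beta^{j}+o(1)\Big),\qquad C\ne0.$$

The sum multiplies the three quantities of Lemma 4.3 by $\Sigma(e^{-2i\beta})$, $\Sigma(e^{-3i\beta})$ and $\Sigma(e^{i\beta})$. This proves (d) for large $n$. **QED**

We now fix $n$.

### 4.4 Stable orbits with prescribed pulses

We call an excursion along the transverse homoclinic orbit of $P$ a *pulse*, and an excursion along its orbit of tangency a *fold*. A run of iterates near $P$ is a *pause*.

**Lemma 4.5.** *Consider a cyclic itinerary consisting of one fold and any number of pulses, separated by pauses of prescribed lengths at least $L/2$, where $L$ is large. For each small $\mu$ there is $\nu=O(e^{-cL})$ such that $T$ has an attracting periodic orbit with this itinerary. The orbit lies within $O(e^{-cL})$ of the corresponding pieces of the two homoclinic orbits, and cluster 2 is transversally stable along it. The constants do not depend on the number of pulses.*

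**Proof:** Use coordinates $(s,y)\in\mathbb R^2\times\mathbb R$ that straighten the local invariant manifolds of $P$. With $\eta$ the centred and scaled unstable coordinate at the start of the fold, the fold has

$$\bar y=C\nu-\eta^2+O(|s|+|\eta|^3+\nu^2),\qquad C\neq0.$$

The rest of the itinerary follows a uniformly hyperbolic set. So its orbit segment is determined smoothly by the initial $s$ and the final $\eta$. The initial $y$ and the final $s$ are $O(e^{-cL})$, as are their first derivatives.

For each $|\eta|\le e^{-cL/2}$, the conditions for a closed orbit can therefore be solved for $\nu$ and the remaining coordinates by contraction. This gives a continuous family of periodic orbits, parametrized by $\eta$. The trace of the monodromy is

$$\Lambda_\eta\big(-2\eta+O(\eta^2+e^{-cL})\big),$$

where $\Lambda_\eta\ne0$ is the expansion along the hyperbolic segment. This changes sign, so it vanishes at some $\eta$.

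By Proposition 4.4(a), each pause contracts the second and third exterior powers by $O(e^{-cL})$. Each excursion expands them by at most a constant. So all the remaining coefficients of the characteristic polynomial are $O(e^{-cL})$, and the orbit is attracting.

The transverse monodromy of cluster 2 is small for the same reason, by Proposition 4.4(c). **QED**

### 4.5 Composing the pulses

Translate $\mathcal D$ and $\Phi(\mathcal D)$ together, away from the origin. Extend $\Phi$ to an orientation-preserving diffeomorphism of the plane that equals $w\mapsto w/2$ near $0$. It suffices to approximate this extension on a large disc centred at $0$, with cluster 1 at the origin. The approximation then also makes cluster 1 transversally stable.

We use the coordinate $w/\delta$ and let $\delta\to0$. Set $L=\lceil\delta^{-1/2}\rceil$. We will have $\mu=O(1/L)$ and pauses of length $L+O(\sqrt L)$.

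In this coordinate, one step of the test map differs from its 2-jet by $O(\delta^2)$ in $C^r$ on bounded sets. Over one pulse and the adjacent half pauses, the partial products of the jets stay bounded. So the test map over this stretch is the composition of $B$ with the linear maps $e^{k(\mu+i\beta)}$ of the half pauses, up to an error

$$O(L\delta^2+e^{-cL})=o(\delta).\tag{4.6}$$

The same holds for the fold, with its own transition jet. Let $G_1$ be the linear part of that jet at $\mu=0$.

*Step 1: blocks.* At $\mu=0$, put $\tilde B=(\det B_1)^{-1/2}B$. A *block* is a finite composition of $\tilde B$ and rotations, regarded as a 2-jet.

The linear part $\tilde B_1$ is not conformal. Hence the products $R\tilde B_1R'\tilde B_1R''$, with $R,R',R''$ rotations, comprise all unimodular matrices of norm at most $\|\tilde B_1\|^2$. The linear parts of blocks therefore fill $SL_2(\mathbb R)$.

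Let $\mathcal C$ be the set of $v\in V$ for which $\mathrm{id}+v$ is a block. It has the following properties.

- It is closed under addition, by composition. It is closed under $v\mapsto-v$, by conjugation with $-I$.
- It is invariant under $SL_2(\mathbb R)$. If blocks $F$ and $F'$ have linear parts $g$ and $g^{-1}$, then the quadratic parts of $F'(\mathrm{id}+v)F$ and $F'F$ differ by $g^{-1}v\circ g$.
- It contains $2v_B$. If $F'$ has linear part $\tilde B_1^{-1}$, then the quadratic parts of $F'\tilde B$ and $(-I)F'(-I)\tilde B$ add up to $2v_B$.

The space $V$ is the sum of two non-isomorphic irreducible representations: the divergence-free fields and the radial fields. Since $B$ is full, $v_B$ has a non-zero component in each. Hence $\mathcal C$ spans $V$.

Call a block *adjustable* if its linear part is a submersive function of its rotation angles. By Sard's theorem some block $R\tilde BR'\tilde BR''$ is adjustable. By the above, it can be completed to an adjustable block whose jet is the identity. Inserting this one makes any block adjustable without changing its jet.

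*Step 2: factorization.* Put $\tilde G=(\det B_1)^{-1/2}G_1$, and write

$$\Phi=\tilde G\circ g\circ e^{\varsigma}\Psi,\qquad g\in SL_2(\mathbb R),\quad\varsigma\in\mathbb R,\quad\Psi(w)=w+O(|w|^2).$$

The isotopy $\Psi(tw)/t$ joins the identity to $\Psi$. It is generated by a time-dependent vector field vanishing to second order at $0$. On compact sets we may approximate this field by polynomial fields of the same kind that are piecewise constant in time.

All such polynomial fields lie in the Lie algebra generated by $V$. To see this, note that the homogeneous fields of each degree split into divergence-free and radial irreducible parts. With $E$ the Euler field and $j\ge2$, the bracket $[y^2\partial_x,x^j\partial_y]$ is non-zero and divergence-free, while $[y^2\partial_x,x^{j-1}E]$ has non-zero divergence. Induction on $j$ proves the claim.

By the Lie–Trotter and commutator formulas, $\Psi$ is therefore approximated in $C^r$ by a finite composition of flows $\exp(t_iv_i)$, with $t_i>0$ and $v_i\in\mathcal C$.

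*Step 3: the itinerary.* For each factor $\exp(t_iv_i)$ in turn, repeat an adjustable block with jet $\mathrm{id}+v_i$ exactly $\lfloor t_i/\delta\rfloor$ times. Append $\lfloor T_0/\delta\rfloor$ adjustable identity blocks, where $T_0$ is large and fixed. Then append a block with linear part $g$, and finally the fold. The number $J$ of pulses is of order $1/\delta$.

Choose $\mu=O(1/L)$ to solve

$$\mu L+\tfrac12\log\det B_1(\mu)=\varsigma/J .$$

Place the $j$th excursion at a time in $[jL,jL+\sqrt L]$. Each pause then acts as a rotation times $(\det B_1)^{-1/2}(1+o(1))$. Since $\beta/2\pi$ is irrational, we can choose the times successively so that each pause realizes any desired rotation up to $o(1)$.

These errors do not accumulate. The scalar part of the linearization after $j$ pulses and pauses depends only on $j$ and the elapsed time, and it equals $e^{\varsigma j/J}(1+o(1))$. For the unimodular part, change the angles of each block by $o(1)$ so as to cancel the error left by its predecessors. This is possible because the blocks are adjustable and of finitely many types.

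Consequently, at the end of each repeated block the accumulated linear part is $e^{\varsigma j/J}(I+o(1))$, uniformly in $j$. In coordinates pulled back by the accumulated linear part, (4.6) shows that a block with jet $\mathrm{id}+v$ acts as

$$w\mapsto w+\delta\big(e^{\varsigma j/J}v(w)+o(1)\big).$$

As $\delta\to0$, this Euler scheme converges in $C^r$. The identity blocks contribute nothing in the limit. On all the other repeated blocks, $j/J=O(1/T_0)$.

Let $\delta\to0$ and then $T_0\to\infty$. The period map approaches $\tilde G\circ g\circ e^\varsigma$ composed with our approximation of $\Psi$. This holds up to a linear change of coordinate, which accounts for the point in a pause at which the period starts.

Lemma 4.5 realizes the itinerary by an attracting periodic orbit along which cluster 2 is transversally stable. Cluster 0 is transversally stable by Lemma 4.1, and cluster 1 by the choice of $\Phi$. As $\gamma\to0$ the parameters approach (3.1). This proves Theorem 3.2. **QED**

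## 5 Consequences

### 5.1 Proof of Theorem 3.1

Take an embedding of the disc that has a topologically mixing hyperbolic attractor with one-dimensional unstable bundle [21]. Such an attractor persists under $C^1$-small perturbations. So Theorem 3.2 gives a stable three-cluster state whose test period map $\Phi$ has an attractor $\Pi$ of this kind. Fix a trapping neighbourhood $U$ of $\Pi$, with an adapted metric and invariant cone fields.

Divide $N-d$ oscillators into three groups of sizes $N_k$, with $|N_k/N-p_k|\le\rho+2/N$. Let $\bar z_k$ be the group means. Consider first the *comparison system*, in which $Z$ is replaced by $\sum p_k\bar z_k$. Take a Poincaré section to the periodic state that is defined by the group means.

In the comparison system, the grouped oscillators evolve autonomously. Let $X$ denote their deviation from the periodic state. The linearized return map for $X$ is the direct sum of the collective return map and copies of the three transverse monodromies. In a maximum of adapted norms, it is a contraction with a constant independent of $N$.

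The remaining $d$ oscillators obey $w_j\mapsto\Phi_X(w_j)$, where $\Phi_0=\Phi$. In the maximum norm, the vector field and its first two derivatives are bounded independently of $N$, and so is the return time. The return map therefore has the same kind of bounds.

Hence, for a radius $r_0$ independent of $N$, the set $\{|X|\le r_0\}\times U^d$ is a trapping region. Its maximal invariant set is $\{0\}\times\Pi^d$.

Give $X$ a large weight in the norm, so that $\partial_X\Phi_X$ is small. Measure the $d$ unstable components of a tangent vector by their maximum, and do the same for all the other components. The cone conditions for $\Phi$ then give cone conditions for the whole return map. Their margins, and the expansion factor, do not depend on $N$ or $d$.

The true vector field differs from the comparison field by $O(\rho+1/N_0)$ in the $C^1$ maximum norm. Small changes of the parameters, and the perturbations allowed in the theorem, are also small in this norm. For small $\rho$ and large $N_0$, the trapping and cone conditions therefore hold along the whole segment joining the two vector fields.

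By the cone criterion and the structural stability of locally maximal hyperbolic sets [25], the true return map has a hyperbolic attractor conjugate to $\Pi^d$. This product is mixing, so the attractor is transitive. Its unstable dimension is $d$. The uniform expansion and the bounded return time give $\chi$, which proves (a).

A transitive hyperbolic attractor of a $C^2$ flow has an ergodic SRB measure of full support. This measure describes almost every point of the basin, and its entropy is the sum of its positive exponents [24]. This gives (b).

For (c), two oscillators in the same group obey the same test equation, whose return map contracts near that group. So they coincide on the attractor. The other $d$ oscillators lie in $U$, away from the clusters. The set on which two of them coincide is a proper closed invariant subset of the attractor. It has measure zero, by ergodicity and full support. **QED**

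### 5.2 Extensive chaos arbitrarily close to Hopf bifurcation

**Corollary 5.1.** *Suppose the bounds on the remainder in (2.1), and the corresponding bounds on its first derivative, hold in the maximum norm uniformly in $N$. Fix $\epsilon/\lambda$, and suppose the parameters (2.2) lie in $\mathcal U$. Then there is $\lambda_0>0$, independent of $N$, such that for $0<\lambda<\lambda_0$ and $N\ge N_0$ the normal form (2.1) satisfies (a) and (b) of Theorem 3.1, with $\chi$ replaced by $\lambda\chi$.*

**Proof:** After the rescaling of Section 2, the remainder is an $S^1$-equivariant perturbation of size $O(\lambda)$, uniformly in $N$. Time has been rescaled by the factor $\lambda/(1-K)\ge\lambda$. **QED**

The hypothesis holds for the cubic multi-way coupling terms of [1], normalized as averages, whatever their coefficients. So these terms are not needed for extensive chaos, and near the bifurcation they cannot destroy it.

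### 5.3 Stable states with many clusters

**Corollary 5.2.** *For every $k\geq1$ there is an open set of parameters such that, for all large $N$, system (1.1) has at least $cN^k$ stable periodic states with $k+3$ clusters. No two of them are related by a symmetry.*

**Proof:** Apply Theorem 3.2 to a map with $k$ attracting fixed points. Place $d_1,\dots,d_k\ge1$ oscillators at these points, with $\sum d_i\le\rho N$. The argument of Section 5.1 now gives a contraction, and hence a stable periodic state, for each choice of $(d_1,\dots,d_k)$. **QED**

## 6 Discussion

We have shown that identical limit cycle oscillators, coupled only through their mean, can have structurally stable chaos with entropy proportional to their number. The oscillators generate their own forcing, and this forcing can give a positive fraction of them any planar dynamics. The construction needs both the amplitude and the phase of each oscillator, since a Plykin attractor requires two dimensions. It therefore complements the phase reduction of [1].

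The result has limits. We give no estimate for $\rho$, $\chi$ or the size of $\mathcal U$, and the construction makes all of them very small. The parameters differ from those simulated in [5, 6, 7], and we do not prove that the attractors seen there are extensive. In those attractors all oscillators are incoherent and the mean field fluctuates strongly. In ours most oscillators lie in clusters and the mean field is nearly periodic. Corollary 5.1 concerns the normal form with its exact $S^1$ symmetry.

Two questions seem natural. Can a fraction of the population close to one be chaotic in a structurally stable way? Can the feedback from the driven oscillators, which we have kept small, be used to realize arbitrary collective dynamics in any dimension?

## Appendix A: Coefficients of the reduced equation

We prove Lemma 4.1. Write $z_0=z_*e^{\zeta}$, and write any other oscillator as $e^\zeta(1+\xi)$. Put $u=|e^\zeta|^2-1$ and $\langle\xi\rangle=p_1\xi_1+p_2\xi_2$. Then (4.1) gives exactly

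$$\begin{aligned}\dot u&=2(1+u)\big[-Ru\sin2\tau+\operatorname{Re}(\kappa\langle\xi\rangle/z_*)\big],\\ \dot\xi&=l\xi-a\bar\xi-a(2|\xi|^2+\xi^2+|\xi|^2\xi)+au(1+\xi)(R-|1+\xi|^2)+\kappa\langle\xi\rangle\Big(1-\frac{1+\xi}{z_*}\Big).\end{aligned}$$

At $\gamma=0$ we have

$$R=4\cos^2\tau,\qquad z_*=-2e^{3i\tau}\cos\tau,\qquad \kappa=ie^{-4i\tau}.$$

Set $\Delta=1+2q$ and $g=8\cos^2\tau\sin2\tau$, and write $\xi=e^{-i\tau}(X-iW)$. We scale $X=O(\gamma^2)$, $W=O(\gamma^3)$ and $u=O(\gamma^4)$, and recall that $p_1,p_2=O(\gamma^2)$. Then

$$\dot X=2W+\operatorname{Re}F,\qquad \dot W=-\operatorname{Im}F,$$

$$\dot u=-gu-\frac{\langle X\rangle\sin8\tau+\langle W\rangle\cos8\tau}{\cos\tau}+O(\gamma^6),$$

where

$$\begin{aligned}F={}&\tfrac12\gamma^2(\sigma+i)(X-iW)-i(2e^{-i\tau}+e^{-3i\tau})X^2-2e^{-3i\tau}XW\\&+i\Delta e^{-i\tau}u+\frac{i\Delta e^{-5i\tau}}{2\cos\tau}\langle X-iW\rangle+O(\gamma^6).\end{aligned}$$

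In the scaled variables this is a slow–fast system, with $u$ fast and $g>0$. Fenichel's theorem [22] gives an attracting slow manifold that is smooth up to $\gamma=0$. It may be chosen independent of $\xi_2$ when $p_2=0$. On it,

$$u=-\frac1{g\cos\tau}\Big[\langle X\rangle\sin8\tau+\langle\dot X\rangle\Big(\frac{\cos8\tau}2-\frac{\sin8\tau}g\Big)\Big]+O(\gamma^6).$$

Substituting into $\ddot X=\frac d{dt}\operatorname{Re}F-2\operatorname{Im}F$, we obtain

$$\ddot X=-\gamma^2X+\gamma^2\sigma\dot X+2\Delta\cos\tau\,X^2-8\sin2\tau\cos\tau\,X\dot X+k_0\langle X\rangle+k_1\langle\dot X\rangle+O(\gamma^6),$$

with

$$k_0=\frac\Delta{\cos\tau}\Big[\frac{2\cos\tau\sin8\tau}g-\cos5\tau\Big]=\Delta^2\tan^2\tau,$$

$$k_1=\frac\Delta{\cos\tau}\Big[\sin5\tau+\frac{\cos9\tau}g-\frac{2\cos\tau\sin8\tau}{g^2}\Big]=\frac{\Delta\tan\tau\,(4q+3)(4q^2+4q-1)}{4(1+q)^2}.$$

Put $X=\gamma^2x/(2\Delta\cos\tau)$ and use the time $\gamma t$. This gives (4.2), with $b=4\sin2\tau/\Delta>0$ and $\theta=k_1/k_0$. The factor $4q^2+4q-1$ has a simple zero at $q=(\sqrt2-1)/2$.

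Finally, at $\gamma=0$ the test equation linearized at $z_*$ has trace $-4\Delta\sin2\tau<0$ and determinant $\Delta^2>0$. Along the solutions considered, its coefficients differ from these constant ones by $O(\gamma^2)$. So cluster 0 is transversally stable. **QED**
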